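\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,fullpage}
\title{First-fit coloring on interval graphs has performance ratio exactly 5}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\theoremstyle{remark}
\newtheorem*{note}{Note}

\newcommand{\F}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}

\begin{document}
\begin{abstract}
Let $\chi_{FF}(G)$ be the largest number of colors that the first-fit algorithm can be made to use on a graph $G$, and let $R$ be the supremum of $\chi_{FF}(G)/\omega(G)$ over interval graphs.

Kierstead, Smith, and Trotter proved $R\ge 5$, and the column construction of Pemmaraju, Raman, and Varadarajan gives $R\le 8$. We prove that $\chi_{FF}(G)\le 5\omega(G)-4$ for every nonempty interval graph $G$. Hence $R=5$. The bound extends to circular-arc graphs, and first-fit uses at most $5p+1$ colors on any graph of pathwidth $p$.
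\end{abstract}

\maketitle

\section{Introduction}\label{intro}

All graphs in this paper are finite and nonempty. The \emph{clique size} $\omega(G)$ of a graph $G$ is the largest number of pairwise adjacent vertices. An \emph{interval graph} has a real interval for each vertex, and two vertices are adjacent exactly when their intervals meet. Such a graph can be properly colored with $\omega(G)$ colors, provided that we see all of it before we start.

The \emph{first-fit} algorithm receives the vertices in an order that it does not control. It gives each one the smallest positive integer that is missing from the neighbors colored so far. In the resulting coloring, a vertex of color $t$ has neighbors of all the colors $1,\ldots,t-1$. Conversely, a proper coloring with this property is produced by first-fit when the vertices arrive in order of color. We write $\chi_{FF}(G)$ for the largest number of colors in such a coloring. The performance ratio of first-fit on interval graphs is
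\[R:=\sup\left\{\frac{\chi_{FF}(G)}{\omega(G)}\;\middle\vert\; G\text{ is an interval graph}\right\}.\]

That $R$ is finite was first proved by Kierstead \cite{HK}, with the bound $40$. Kierstead and Qin \cite{KQ} lowered this to $25.72$. Pemmaraju, Raman, and Varadarajan \cite{PRV} introduced the column construction and reached $10$. A closer analysis of that construction gives $8$, as was shown by Brightwell, Kierstead, and Trotter (unpublished) and by Narayanaswamy and Subhash Babu \cite{NSB}. In the other direction, $R\ge4$ is due to Witsenhausen \cite{Wits} and to Chrobak and \'Slusarek \cite{CS}, and $R\ge4.45$ to \'Slusarek \cite{Sl}. Kierstead, Smith, and Trotter \cite{KST} proved $R\ge 5$ by building configurations called caps. They also showed that caps of a special kind, the binary ones, can do no better. To our knowledge, the bounds have stood at $5\le R\le 8$ since then.

We close the gap. Theorem~\ref{main} states that
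\[\chi_{FF}(G)\le 5\omega(G)-4\]
for every interval graph $G$, and so
\[R=5.\]
The column construction searches for one point of the line that lies in many intervals. We instead spread $5$ units of weight over the line so that every color class covers at least $1$ unit. A heavily covered point then exists by averaging.

Section~\ref{s2} reduces the problem to finding these weights. Section~\ref{s3} finds them by an induction on the number of colors, using a classical fact about three convex sets. In Section~\ref{s4} we deduce $R=5$, along with bounds for pathwidth, posets, and circular-arc graphs. Section~\ref{nocap} removes the word ``binary'' from the impossibility theorem of \cite{KST}.

\section{Walls and weights}\label{s2}

A first-fit coloring of an interval graph is usually drawn as a \emph{wall} \cite{GL,KST}, with the intervals of color $t$ laid side by side at height $t$. All we need to retain from this picture is the set of points covered at each height.

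Let $[n]=\{1,\ldots,n\}$. A \emph{segment} is a nonempty set $[a,b]$ of consecutive integers.

\begin{defn}
Let $A_1,\ldots,A_m$ be nonempty subsets of $[n]$, called \emph{courses}, where $m\ge 1$. The \emph{bricks} of a course are the maximal segments contained in it. The sequence $A_1,\ldots,A_m$ is a \emph{stack} if every brick of $A_t$ meets $A_j$ whenever $j<t$. The \emph{height} of the stack is $m$. Its \emph{load} is the maximum, over $x\in[n]$, of the number of indices $t$ with $x\in A_t$.
\end{defn}

Distinct bricks of one course are disjoint.

The \emph{pathwidth} of a graph is the least $p$ for which each vertex $v$ can be given a segment $I_v$ so that adjacent vertices have intersecting segments and no point lies in $I_v$ for more than $p+1$ vertices $v$. An interval graph $G$ has pathwidth at most $\omega(G)-1$. To see this, choose a finite set of reals that meets every interval and every nonempty intersection of two intervals. Number these reals in increasing order, and replace each interval by the segment of those that it contains. The graph is unchanged.

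The next proposition merges overlapping segments of one color, as in the reduction from pathwidth to interval graphs by Dujmovi\'c, Joret, and Wood \cite{DJW}.

\begin{prop}\label{tostack}
If $G$ has pathwidth $p$, then there is a stack of height $\chi_{FF}(G)$ and load at most $p+1$.
\end{prop}
\begin{proof}
Take segments $I_v\subseteq[n]$ as in the definition of pathwidth, and a first-fit coloring with $\chi_{FF}(G)$ colors. Let $A_t$ be the union of the segments $I_v$ with $v$ of color $t$. A brick of $A_t$ contains one of these segments $I_v$. For $j<t$, the vertex $v$ has a neighbor of color $j$, so $I_v$ meets $A_j$. A point in $k$ courses lies in the segments of at least $k$ vertices, so the load is at most $p+1$.
\end{proof}

Fix a stack $A_1,\ldots,A_m$. For a function $\mu\colon[n]\to[0,\infty)$ and a set $S\subseteq[n]$, let $\mu(S)=\sum_{x\in S}\mu(x)$. If the load of the stack is at most $k$, then exchanging the order of summation gives
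\begin{equation}\label{count}
\sum_{t=1}^m\mu(A_t)\le k\,\mu([n]).
\end{equation}

\begin{defn}
Let $1\le t\le m$. A function $\mu\colon[n]\to[0,\infty)$ is a \emph{$t$-weighting} if
\[\mu([n])=\mu(A_1)=5\qquad\text{and}\qquad \mu(A_j)\ge1\text{ for all }j\le t.\]
\end{defn}

The $t$-weightings form a compact convex subset of $\mathbb{R}^n$. By \eqref{count}, our task is to show that this set is nonempty when $t=m$. The tool is the three-set case of a theorem of Klee \cite{Klee} and Berge \cite{Berge}. We include the standard proof.

\begin{lemma}\label{three}
Let $C_1,C_2,C_3\subseteq\mathbb{R}^n$ be compact convex sets whose union is convex. If every two of them have a common point, then all three do.
\end{lemma}
\begin{proof}
Suppose not. Then some hyperplane $H$ strictly separates $C_1\cap C_2$ from $C_3$. For $i=1,2$, the convex set $C_i$ has points on both sides of $H$, so it contains a point $p_i\in H$. The line segment from $p_1$ to $p_2$ lies in $H$ and in $C_1\cup C_2\cup C_3$, and hence in $C_1\cup C_2$. It is connected and meets both of the closed sets $C_1$ and $C_2$, so it meets $C_1\cap C_2$. But $H$ misses $C_1\cap C_2$.
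\end{proof}

\section{Anchored weightings}\label{s3}

To pass from $t-1$ to $t$ we need a supply of weightings, one concentrated near each place where the stack might continue upward. Let $\F_t$ be the family of segments in $[n]$ that meet all of $A_1,\ldots,A_t$. Three properties are immediate:
\begin{itemize}
\item every brick of $A_t$ belongs to $\F_t$;
\item a segment in $[n]$ that contains a member of $\F_t$ belongs to $\F_t$;
\item $\F_t\subseteq\F_{t-1}$ for $t\ge2$.
\end{itemize}
For a segment $Z$, we denote the weight to its left and to its right by
\[\mu^-(Z)=\sum_{x<\min Z}\mu(x)\qquad\text{and}\qquad\mu^+(Z)=\sum_{x>\max Z}\mu(x).\]

\begin{defn}
A $t$-weighting $\mu$ is \emph{right-anchored at $b$} if every $Z\in\F_t$ satisfies:
\begin{enumerate}
\item[(R1)] if $\max Z\le b$, then $\mu(Z)\ge\mu^-(Z)$;
\item[(R2)] if $\max Z\ge b$, then $\mu(Z)\ge\mu^+(Z)$;
\item[(R3)] if $b\in Z$, then $\mu(Z)\ge1$.
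\end{enumerate}
It is \emph{left-anchored at $a$} if every $Z\in\F_t$ satisfies:
\begin{enumerate}
\item[(L1)] if $\min Z\le a$, then $\mu(Z)\ge\mu^-(Z)$;
\item[(L2)] if $\min Z\ge a$, then $\mu(Z)\ge\mu^+(Z)$;
\item[(L3)] if $a\in Z$, then $\mu(Z)\ge1$.
\end{enumerate}
\end{defn}

Informally, a member of $\F_t$ weighs at least as much as everything beyond it, as seen from the anchor. The reflection $x\mapsto n+1-x$ interchanges the two definitions.

\begin{prop}\label{anchor}
Let $1\le t\le m$ and $[a,b]\in\F_t$. Then there is a $t$-weighting that is right-anchored at $b$, and there is a $t$-weighting that is left-anchored at $a$.
\end{prop}

The proof is by induction on $t$ and takes up the rest of this section. By symmetry, at each stage it is enough to construct the right-anchored weightings.

\begin{lemma}\label{base}
Proposition~\ref{anchor} holds for $t=1$.
\end{lemma}
\begin{proof}
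Let $p$ be the largest point of $A_1$ with $p\le b$. It exists because $[a,b]$ meets $A_1$. Let $q$ be the smallest point of $A_1$ with $q\ge b$, or let $q=p$ if there is none. Put weight $4$ on $p$ and add weight $1$ to $q$. The result $\mu$ is a $1$-weighting.

Let $Z\in\F_1$. If $\max Z\le b$, then $\min Z\le p$ and $\mu^-(Z)=0$, which gives (R1). If $\max Z\ge q$, then $\mu^+(Z)=0$. If $b\le\max Z<q$, then $p\in Z$ and $\mu(Z)=4>1=\mu^+(Z)$. This gives (R2). Finally, if $b\in Z$, then $Z$ contains $p$ or $q$, which gives (R3).
\end{proof}

Now let $t\ge2$, and assume both assertions of the proposition for $t-1$. We treat the right ends $b$ of members of $\F_t$ in decreasing order. So fix such a $b$, and assume that there is a $t$-weighting right-anchored at $b'$ whenever $b'>b$ is the right end of a member of $\F_t$.

The assertion to be proved does not involve $a$, so we may let $X=[a,b]$ be the shortest member of $\F_t$ with right end $b$. Then
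\begin{equation}\label{shortest}
Z\in\F_t\text{ and }\max Z\le b\quad\Longrightarrow\quad\min Z\le a,
\end{equation}
because the segment $[\min Z,b]$ also belongs to $\F_t$. Since $X\in\F_{t-1}$, there are $(t-1)$-weightings $\alpha$ and $\beta$ such that
\[\alpha\text{ is right-anchored at }b\qquad\text{and}\qquad\beta\text{ is left-anchored at }a.\]
Their anchoring conditions hold for all members of $\F_{t-1}$, and in particular for all members of $\F_t$.

If $b\in A_t$, then (R3) applied to the brick of $A_t$ through $b$ gives $\alpha(A_t)\ge1$. In this case $\alpha$ is the required weighting. Assume from now on that $b\notin A_t$. Let $W$ be a brick of $A_t$ that meets $X$. Then $\max W<b$, so $\min W\le a$ by \eqref{shortest}. Thus
\begin{equation}\label{W}
W\in\F_t,\qquad a\in W,\qquad\max W<b.
\end{equation}

Let
\[\Y=\{Z\in\F_t\mid\min Z>a\}.\]
By \eqref{shortest}, every member of $\Y$ has its right end strictly to the right of $b$. Let $K$ be the set of $(t-1)$-weightings $\mu$ such that
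\begin{enumerate}
\item[(K1)] $\mu(Z)\ge\mu^-(Z)$ for all $Z\in\F_t$ with $\max Z\le b$, and
\item[(K2)] $\mu(Z)\ge\mu^+(Z)$ for all $Z\in\Y$.
\end{enumerate}
Define three subsets of $K$:
\begin{align*}
C_1&=\{\mu\in K\mid\mu(X)\ge\mu^+(X)\},\\
C_2&=\{\mu\in K\mid\mu(Y)\ge1\text{ for all }Y\in\Y\text{ with }b\in Y\},\\
C_3&=\{\mu\in K\mid\mu(A_t)\ge1\}.
\end{align*}
Each of $K,C_1,C_2,C_3$ is bounded and is defined by finitely many weak linear inequalities, so each is compact and convex.

\begin{lemma}\label{enough}
Every $\mu\in C_1\cap C_2\cap C_3$ is a $t$-weighting right-anchored at $b$.
\end{lemma}
\begin{proof}
Membership in $C_3$ makes $\mu$ a $t$-weighting, and (R1) is (K1). Conditions (R2) and (R3) concern only segments $Z\in\F_t$ with $\max Z\ge b$. If such a $Z$ is in $\Y$, they follow from (K2) and $\mu\in C_2$. Otherwise $Z\supseteq X$. Then $\mu\in C_1$ gives
\[\mu(Z)\ge\mu(X)\ge\mu^+(X)\ge\mu^+(Z).\]
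Also $\mu(X)\ge\mu^-(X)$ by (K1). As $\mu^-(X)+\mu(X)+\mu^+(X)=5$, we get $\mu(Z)\ge\mu(X)\ge5/3$.
\end{proof}

\begin{lemma}\label{pairs}
Every two of $C_1,C_2,C_3$ have a common point.
\end{lemma}
\begin{proof}
First, $\alpha\in C_1\cap C_2$. It satisfies (K1) by (R1). It satisfies (K2) and $\alpha(X)\ge\alpha^+(X)$ by (R2). It lies in $C_2$ by (R3).

Second, $\beta\in C_1\cap C_3$. It satisfies (K1) by \eqref{shortest} and (L1). It satisfies (K2) and $\beta(X)\ge\beta^+(X)$ by (L2). Since $a\in W$, condition (L3) gives $\beta(A_t)\ge\beta(W)\ge1$.

It remains to find a point of $C_2\cap C_3$. If $\Y$ is empty, then $C_2=K$ and $\beta$ will do. Otherwise let $b'$ be the smallest right end of a member of $\Y$. Then $b'>b$, so there is a $t$-weighting $\gamma$ right-anchored at $b'$. It satisfies (K1) by (R1), and (K2) by (R2) and the choice of $b'$. Being a $t$-weighting, it lies in $C_3$. A member of $\Y$ that contains $b$ must also contain $b'$, so (R3) gives $\gamma\in C_2$.
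\end{proof}

The next lemma is where the number $5$ is needed.

\begin{lemma}\label{cover}
$K=C_1\cup C_2\cup C_3$.
\end{lemma}
\begin{proof}
Suppose that $\mu\in K$ lies in neither $C_1$ nor $C_2$. We show that $\mu(A_t)\ge1$.

Since $\mu\notin C_2$, there is $Y\in\Y$ with $b\in Y$ and $\mu(Y)<1$. Every point to the right of $X$ lies in $Y$ or to the right of $Y$. So $\mu\notin C_1$ and (K2) give
\begin{equation}\label{light}
\mu(X)<\mu^+(X)\le\mu(Y)+\mu^+(Y)\le2\mu(Y)<2.
\end{equation}
By \eqref{W} and (K1), we have $\mu^-(W)\le\mu(W)$. Since $Y\in\F_t$, some brick $Z$ of $A_t$ meets $Y$.

If $Z=W$, then $W\cup Y$ is a segment. So every point is in $W\cup Y$, to the left of $W$, or to the right of $Y$. Hence
\[5\le\mu^-(W)+\mu(W)+\mu(Y)+\mu^+(Y)<2\mu(W)+2,\]
and $\mu(A_t)\ge\mu(W)>3/2$.

If $Z\ne W$ (see Figure~\ref{chain}), then $Z$ is disjoint from $W$, so $a\notin Z$. But $Z$ meets $Y$, which lies to the right of $a$. Therefore $Z\in\Y$, and $\mu^+(Z)\le\mu(Z)$ by (K2). Each of $W,X,Y,Z$ meets the next, so their union is a segment. Every point is in this union, to the left of $W$, or to the right of $Z$. By \eqref{light},
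\begin{align*}
5&\le\mu^-(W)+\mu(W)+\mu(X)+\mu(Y)+\mu(Z)+\mu^+(Z)\\
&<2\mu(W)+2+1+2\mu(Z).
\end{align*}
Hence $\mu(A_t)\ge\mu(W)+\mu(Z)>1$.
\end{proof}

\begin{figure}
\begin{center}
\setlength{\unitlength}{1mm}
\begin{picture}(120,32)(0,-5)
\put(0,2){\line(1,0){120}}
\put(32,1){\line(0,1){2}}
\put(60,1){\line(0,1){2}}
\put(32,-2){\makebox(0,0){$a$}}
\put(60,-2){\makebox(0,0){$b$}}
\put(10,6){\framebox(26,5){$W$}}
\put(80,6){\framebox(26,5){$Z$}}
\put(32,13){\framebox(28,5){$X$}}
\put(56,20){\framebox(28,5){$Y$}}
\end{picture}
\end{center}
\caption{Together, $X$ and $Y$ weigh less than $3$. The bricks $W$ and $Z$ carry at least half of the remaining weight.}\label{chain}
\end{figure}

\begin{proof}[Proof of Proposition~\ref{anchor}]
Lemma~\ref{base} is the base case. In the inductive step, Lemmas~\ref{pairs} and \ref{cover} show that Lemma~\ref{three} applies to $C_1,C_2,C_3$. So these sets have a common point. By Lemma~\ref{enough}, it is a $t$-weighting right-anchored at $b$. This completes the downward induction on $b$. The same argument applied to the reflected stack gives the left-anchored $t$-weightings.
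\end{proof}

\begin{note}
One could ask for $\mu(Z)\ge\kappa\mu^{\pm}(Z)$ in the anchoring conditions, with any constant $\kappa>0$. The last computation in Lemma~\ref{cover} then calls for total weight $3+\kappa+1/\kappa$. This is smallest at $\kappa=1$, where it meets the lower bound of \cite{KST}.
\end{note}

\section{The exact ratio}\label{s4}

\begin{prop}\label{height}
A stack of load at most $k$ has height at most $5k-4$.
\end{prop}
\begin{proof}
Let the height be $m$. Since $[n]\in\F_m$, Proposition~\ref{anchor} provides an $m$-weighting. By \eqref{count}, we have $5+(m-1)\le5k$.
\end{proof}

Let $F(k)$ be the maximum of $\chi_{FF}(G)$ over interval graphs of clique size $k$. We quote the lower bound of Kierstead, Smith, and Trotter \cite[Sections 2--4]{KST}: for every $r<5$ there is a constant $B$ such that $F(k)\ge rk-B$ for all $k\ge1$.

\begin{thm}\label{main}
Every graph $G$ of pathwidth $p$ has $\chi_{FF}(G)\le5p+1$. In particular, every interval graph $G$ has
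\[\chi_{FF}(G)\le5\omega(G)-4.\]
Consequently $R=\lim_{k\to\infty}F(k)/k=5$, and no graph attains the supremum $R$.
\end{thm}
\begin{proof}
Propositions~\ref{tostack} and \ref{height} give $\chi_{FF}(G)\le5(p+1)-4$. For an interval graph, $p+1\le\omega(G)$. The last assertion follows from this bound and the quoted lower bound.
\end{proof}

The previous bound in terms of pathwidth was $8(p+1)$, from \cite{DJW}. Interval graphs show that the coefficient $5$ is best possible here too.

First-fit partitions a poset into chains by coloring its incomparability graph. For $s\ge2$, consider a poset of width $w$ that does not contain two disjoint $s$-element chains with no comparabilities between them. Dujmovi\'c, Joret, and Wood \cite{DJW} proved that its incomparability graph has pathwidth at most $(2s-3)w-1$. They deduced that first-fit uses at most $8(2s-3)w$ chains. Theorem~\ref{main} improves this as follows.

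\begin{cor}
First-fit partitions such a poset into at most $5(2s-3)w-4$ chains.
\end{cor}

A \emph{circular-arc graph} is the intersection graph of a family of arcs of a circle. Lekeas \cite{Lek} gave the bound $9\omega(G)$ for these graphs. They include the interval graphs, and they turn out to have the same performance ratio.

\begin{cor}
Every circular-arc graph $G$ has $\chi_{FF}(G)\le5\omega(G)-4$.
\end{cor}
\begin{proof}
As with intervals, we may keep only finitely many points of the circle, and so identify it with $\mathbb{Z}/q\mathbb{Z}$ for some $q$. A \emph{lift} of a vertex is a segment of $\mathbb{Z}$ that reduces bijectively modulo $q$ to the arc of that vertex. If $u$ and $v$ are adjacent, then every lift of $v$ meets some lift of $u$.

Take a first-fit coloring with $m$ colors, and give each lift the color of its vertex. Choose one lift of color $m$. Then, for $t=m,m-1,\ldots,2$ in turn, for each chosen lift of color $t$ and each $j<t$, choose a lift of color $j$ that meets it. Only finitely many lifts are chosen. Let $A_t$ be the union of those of color $t$. After a translation, $A_1,\ldots,A_m$ is a stack. If an integer lies in $k$ courses, then its residue lies in $k$ arcs, so the load is at most $\omega(G)$. Now apply Proposition~\ref{height}.
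\end{proof}

\section{No 5-cap exists}\label{nocap}

The lower bound in \cite{KST} comes from $r$-caps with $r$ tending to $5$. That paper also proves that no binary $5$-cap exists. Theorem~\ref{main} rules out all $r$-caps with $r>5$, and we now treat $r=5$. Here is the definition from \cite{KST}, with nonnegative depths in place of nonpositive colors.

\begin{defn}
Take a finite family of real intervals $I_v$, each with a \emph{depth} $g(v)\in\{0,1,\ldots\}$. Suppose that intervals of equal depth are disjoint, and that depth $0$ occurs. Suppose also that each $v$ has a positive integer $d_v$ and an interval $J_v\subseteq I_v$ of positive length, where any two of the $J_v$ are equal or disjoint. These data form an \emph{$r$-cap} if the following hold for every $v$.
\begin{enumerate}
\item \emph{Emptiness}: every $I_u$ that meets $J_v$ has $g(u)<d_v$.
\item \emph{Sparseness}: the intervals $I_u$ that meet $J_v$ have at most $d_v/r$ distinct depths.
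\item \emph{Support}: $I_v$ meets an interval of depth $i$ for every integer $i$ with $g(v)\le i<d_v$.
\end{enumerate}
\end{defn}

By \cite[Proposition 2]{KST}, if an $r$-cap exists, then there is a constant $B$ such that $F(k)\ge rk-B$ for all $k\ge1$. We adapt the construction behind that result, thickening the cap but not the walls placed beneath it.

\begin{thm}
There is no $5$-cap.
\end{thm}
\begin{proof}
Suppose there is one. Fix a positive integer $B$ with $F(k)\ge5k-B$ for all $k\ge1$. If several $v$ have the same $J_v$, we may replace their values $d_v$ by the least of them, and the three conditions persist. So we assume that $d_v$ depends only on $J_v$. Let $w_v\le d_v/5$ be the number of depths counted in the sparseness condition, and let $d=\max_v d_v$. By emptiness, all depths are less than $d$.

Set $N=2B$, $k=Nd$, and $m=5k-B$. Then $m>Nd$. To each color $j\in\{1,\ldots,m\}$ assign the depth $\lfloor(m-j)/N\rfloor$. Each depth less than $d$ is assigned to exactly $N$ colors, and color $j$ has depth at least $d_v$ if and only if $j\le m-Nd_v$. Build a colored family of intervals in two steps.
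\begin{enumerate}
\item For each $v$, take $N$ copies of $I_v$, one in each color of depth $g(v)$.
\item Into each distinct interval $J_v$, squeeze a first-fit colored family of intervals with clique size at most $k-Nw_v$ and exactly $m-Nd_v$ colors. Such a family exists because
\[F(k-Nw_v)\ge5k-5Nw_v-B\ge m-Nd_v,\]
and surplus colors can be deleted from the top.
\end{enumerate}
By emptiness, intervals of the same color are disjoint. A copy of $I_v$ meets every color $j\le m-Nd_v$ inside $J_v$. It meets the remaining colors below its own by the support condition. So we have a first-fit coloring with $m$ colors. A point of $J_v$ lies in at most $Nw_v+(k-Nw_v)=k$ intervals, and a point outside all $J_v$ lies in at most $Nd=k$.

As in Section~\ref{s2}, this family gives a stack $A_1,\ldots,A_m$ of load at most $k$. A cap interval of depth $0$ becomes a segment $X\in\F_m$ that is contained in each of the top $N$ courses. Let $\mu$ be an $m$-weighting right-anchored at $\max X$. By (R1) and (R2), we have $\mu(X)\ge5/3$. Now \eqref{count} gives
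\[5k\ge(m-N)+\frac53N=5k-B+\frac43B,\]
a contradiction.
\end{proof}

Our results give $4\le5k-F(k)=o(k)$. They do not determine the order of growth of this difference, or whether it is unbounded.

\end{document}
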